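\documentclass{article}
\usepackage{amsmath,amssymb}

\title{Counting the Coherence Laws of Iterated Loop Spaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{defin}{\bf Definition}[section]
\newtheorem{pro}{\bf Proposition}[section]
\newtheorem{lemma}{\bf Lemma}[section]
\newtheorem{cor}{\bf Corollary}[theorem]
\newcounter{remark}[section]
\newcounter{example}[section]
\newcommand{\Remark}{\medskip\noindent\stepcounter{remark}{\bf Remark \thesection.\theremark\ \ }}
\newcommand{\Example}{\medskip\noindent\stepcounter{example}{\bf Example \thesection.\theexample\ \ }}
\newcommand{\Proof}{\noindent{\bf Proof. \ }}
\newcommand{\Q}{\hfill$\Box$\medskip}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathfrak B}
\newcommand{\one}{\mathbf 1}
\newcommand{\Br}{\operatorname{Bar}}
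\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\maketitle

\begin{abstract}
Stasheff's description of loop spaces uses one coherence law in each arity $k$. The known descriptions of $n$-fold loop spaces use at least $n^{k-1}$, one for each Fox--Neuwirth cell.

We show that almost all of them are redundant. For $n\ge 3$ there is a cofibrant $E_n$-operad with $e^{o(k)}$ generating cells in arity $k$. The integral chain operad of $E_2$ has a model with quasi-polynomially many generators, and polynomially many never suffice.

The main step is a bound on the homology of braid groups. Over any field, the total Betti number of a representation $V$ of $B_k$ is at most $\exp(O(\log^3k))\dim V$, in place of the classical $2^{k-1}\dim V$. For tensor powers of braided vector spaces, and so for Hurwitz spaces, we find the optimal constant: it is the number of partitions of $k$ into powers of two.
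\end{abstract}

\section{Introduction.}

\subsection{History of the problem.}

A connected space is a loop space when its multiplication satisfies a sequence of coherence laws, one for each associahedron \cite{St}. In \cite{B1} Batanin asked for the corresponding combinatorics for $n$-fold loop spaces, which the symmetric operads had left implicit, and proposed to find it in the theory of $n$-operads.

The answer given in \cite{B2} has a generating operation in $k$ variables for each pruned $n$-tree with $k$ tips. There are $n^{k-1}$ such trees. They also index the Fox--Neuwirth cells of the space $U_k(\R^n)$ of $k$ unordered distinct points in $\R^n$ \cite{FN}, and the generators of the chain operads of \cite{GJ,Mar}.

It is natural to ask how many of these laws are really needed. Over the rationals, formality and Koszul duality give a very small model. For spaces, or over the integers, we know of no earlier model of less than exponential size.

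\subsection{Coherence laws and twisted homology.}

Our operads have no nullary operations, and their only unary operation is the identity.

\begin{defin}
A cell operad is a topological symmetric operad obtained from the trivial one by freely attaching orbits of cells $\Sigma_k\times D^d$, in order of increasing arity $k$. Each attached orbit is called a coherence law of arity $k$. Cell operads in chain complexes of abelian groups are defined in the same way.
\end{defin}

On an algebra $X$, a coherence law is a map $D^d\times X^k\to X$ whose restriction to the boundary of the disc is prescribed by the earlier laws.

We will see that the number of laws is controlled by the Betti numbers of $U_k(\R^n)$ with coefficients in {\it all} local systems, divided by the rank. For $n=2$ these are the Betti numbers of representations $V$ of the braid group $B_k$. Counting Fox--Neuwirth cells gives
\begin{equation}\label{classical}
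\dim H_i(B_k;V)\le \binom{k-1}{i}\dim V,\qquad \dim H_*(B_k;V)\le 2^{k-1}\dim V .
\end{equation}
These numbers have an independent interest, because they govern the error terms in arithmetic statistics over function fields \cite{EVW,ETW,ES,Ma}. For Hurwitz spaces much more is known in low degrees, with constants depending on the group \cite{EVW,ETW,LL}. For the total Betti number we know of no earlier improvement on the exponential factor in (\ref{classical}).

\subsection{Results and method.}

\begin{theorem}\label{A}
Let $V$ be a finite dimensional representation of $B_k$ over any field. Let $i\ge1$ and $D=\lceil\log_2(i+1)\rceil$. Then
$$\sum_{r\le i}\dim H_r(B_k;V)\le (2i+1)^{D(D+1)}\dim V .$$
In particular $\dim H_*(B_k;V)\le\exp(O(\log^3k))\dim V$, with an absolute implied constant.
\end{theorem}

Let $b(k)$ be the number of partitions of $k$ into powers of two. Mahler \cite{Mah} showed that $\log b(k)\sim(\log k)^2/(2\log2)$, and Fuks \cite{Fuks} showed that $\dim H_*(B_k;\F_2)=b(k)$. So the exponent $3$ above cannot be lowered below $2$. Among tensor powers, Fuks' example is the worst case.

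\begin{theorem}\label{B}
Let $X$ be a finite dimensional braided vector space over any field. Then
$$\dim H_*(B_k;X^{\otimes k})\le b(k)\,(\dim X)^k .$$
Equality holds for all $k$ when the field is $\F_2$ and the braiding is the identity.
\end{theorem}

From Theorem \ref{A} and a variant for higher $n$ we deduce the following.

\begin{theorem}\label{C}
\begin{itemize}
\item[(a)] For every $n\ge3$ there is a cell $E_n$-operad with $e^{o(k)}$ coherence laws of arity $k$.
\item[(b)] The integral chain operad of $E_2$ is weakly equivalent to a cell operad with at most $\exp(O(\log^3k))$ coherence laws of arity $k$.
\item[(c)] For $n\ge2$, every cell $E_n$-operad, in spaces or in chain complexes, has at least $\exp(c_n\log^nk)$ coherence laws of arity $k$ for large $k$, where $c_n>0$.
\end{itemize}
\end{theorem}

The Fox--Neuwirth complex is the bar complex of a quantum shuffle bialgebra \cite{ETW}. Our proof has three ingredients. First, we enlarge the class of coefficients to all representations of the universal graded bialgebra of Kapranov and Schechtman \cite{KS}, where we can argue by composition series. Second, we factorise a simple representation according to slopes. This separates a part generated in weight one from parts with at most half as many particles. Third, we find a power series in the dimensions which bounds the homology and is compatible with both of these steps.

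Some of the tools have close precedents. The word length filtration of the shuffle algebra, and the splitting off of its Nichols algebra, are used in \cite{ETW}. Gra\~na and Heckenberger \cite{GH} factorise graded Hopf algebras using Lyndon words; see also \cite{We}. Our factorisation is a variant modelled on the Harder--Narasimhan factorisation of Hall algebras \cite{Re}. Lemma \ref{golod} adapts a classical estimate for algebras generated in degree one, which goes back to Golod and also follows from Anick's resolution \cite{An}. The passage from homology to cells follows Wall \cite{Wa}.

\section{Systems.}

\subsection{Graded bialgebras and their representations.}

Fix a field $\F$. Until the last section, categories are $\F$-linear, additive and idempotent complete, and functors are $\F$-linear.

A {\it graded bialgebra} in a braided monoidal category is a family $A=(A_w)_{w\ge0}$ with $A_0=\one$, an associative unital multiplication $m$, and a coassociative counital comultiplication $\Delta$ which is an algebra map. It has an antipode because $A_0=\one$. A {\it bigraded bialgebra} is defined in the same way, with degrees $(0,0)$ and $(w,t)$ for $1\le t\le w$. In both cases we call $w$ the {\it weight}. Let $\B$ and $\B_2$ be the braided monoidal categories freely generated by a graded and by a bigraded bialgebra.

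A {\it word} $\mu=(\mu_1,\dots,\mu_s)$ is a sequence of positive integers. It has length $s$ and weight $\sum\mu_j$, and we put $A_\mu=A_{\mu_1}\otimes\dots\otimes A_{\mu_s}$. A word $\nu$ {\it refines} $\mu$ if $\mu$ is obtained from it by adding up groups of consecutive letters. Then there are maps $m:A_\nu\to A_\mu$ and $\Delta:A_\mu\to A_\nu$.

If $\nu$ and $\nu'$ both refine $\mu$, the bialgebra axiom writes $A_\nu\to A_\mu\to A_{\nu'}$ as a sum of composites
\begin{equation}\label{mackey}
A_\nu\xrightarrow{\ \Delta\ }A_\rho\xrightarrow{\ c\ }A_{\rho'}\xrightarrow{\ m\ }A_{\nu'} .
\end{equation}
Here $\rho$ refines $\nu$, $\rho'$ refines $\nu'$, and the braiding $c$ permutes only letters lying over the same letter of $\mu$. When $\mu$ has one letter, the terms are indexed by the matrices of non-negative integers with row sums $\nu$ and column sums $\nu'$.

\begin{defin}
A system of weight $k$ is a functor $E$ from the weight $k$ part of $\B$ to finite dimensional vector spaces.
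\end{defin}

So a system consists of spaces $E(\mu)$, for words of weight $k$, and operators $m,\Delta,c^{\pm1}$ which merge, split and interchange adjacent letters. These satisfy the axioms of a braided bialgebra, and operators acting in disjoint places commute. We do not assume that $E(\mu)$ is a tensor product. The systems of weight $k$ form an abelian category whose objects have finite length. By \cite{KS} they are the perverse sheaves on $\operatorname{Sym}^k\mathbb C$ for the diagonal stratification, but we will not use this.

\Example Let $V$ be a representation of $B_k$. The {\it shuffle system} $E_V$ has $E_V(\mu)=V$ for all $\mu$. Here $\Delta$ is the identity, $c$ acts by cabled braids, and $m$ is the sum of the positive braids lifting the shuffles of two adjacent blocks. This is the quantum shuffle bialgebra \cite{Ro} of the linearised braid category, followed by the functor $V$.

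\subsection{Bar complexes and test series.}

Let $\Br A=\bigoplus_\mu A_\mu$ be the reduced bar complex. Its differential is the alternating sum of the multiplications of adjacent letters. We grade it by
$$r=\text{weight}-\text{length},$$
and write $H^r(E)$ for the cohomology of $E(\Br A)$. Put $\beta_i(E)=\sum_{r\le i}\dim H^r(E)$. This number is subadditive in short exact sequences of systems.

For a shuffle system the bar complex is the Fox--Neuwirth, or Salvetti, cochain complex of the braid group \cite{DS,ETW}. Thus
\begin{equation}\label{FN}
H^r(E_V)\cong H^r(B_k;V\otimes\mathrm{sgn}).
\end{equation}

Let $h_1,h_2,\dots$ be commuting variables, with $h_j$ of weight $j$, and put $h_0=1$. For a power series $\Psi$ in these variables and a system $E$ of weight $k$, define $\langle\Psi,E\rangle$ by replacing each monomial $h_{\mu_1}\cdots h_{\mu_s}$ of weight $k$ by $\dim E(\mu)$ and discarding the other monomials. This is well defined because $c$ is invertible, and it is additive in exact sequences. Inequalities between series are meant coefficientwise, and $[\Psi]_{\le u}$ denotes the part of weight at most $u$.

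The series which we need is
$$\Gamma(h)=\prod_{s\ge0}\Big(\sum_{j\ge0}h_j^{\,2^s}\Big).$$
Keeping only $j=0,1$ gives
\begin{equation}\label{pad}
\Gamma(h)\ \ge\ \prod_{s\ge0}(1+h_1^{2^s})=(1-h_1)^{-1}.
\end{equation}
Substituting $x^j$ for $h_j$ turns $\Gamma$ into $\sum_k b(k)x^k$.

We will also meet families $Z(\mu^1,\dots,\mu^N)$ which are systems in each variable, of weights $l_1,\dots,l_N$, with the operators in different variables commuting. The bar construction makes $Z$ an $N$-fold complex. Series in $N$ sets of variables can be paired with $Z$.

\begin{lemma}\label{multi}
The cohomology of the total complex of $Z$ in degree $r$ has dimension at most $\sum_{r_1+\dots+r_N=r}\dim H^{r_1}\cdots H^{r_N}Z$. Suppose that $\Psi_j\ge0$, and that $\beta_{i_j}(E)\le\langle\Psi_j,E\rangle$ for all systems $E$ of weight $l_j$. Then
$$\sum_{r_1\le i_1,\dots,r_N\le i_N}\dim H^{r_1}\cdots H^{r_N}Z\ \le\ \langle\Psi_1\otimes\dots\otimes\Psi_N,Z\rangle .$$
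\end{lemma}

\Proof The first statement follows by applying the spectral sequence of a double complex $N-1$ times. For the second, $H^{r_2}\cdots H^{r_N}Z$ is a system in the first variable, whose value at $\mu$ is the iterated cohomology of $Z(\mu,-)$. Apply the hypothesis on $\Psi_1$ to it, and use induction on $N$. \Q

\subsection{Simple systems.}

\begin{pro}\label{simple}
Let $E$ be a simple system of weight $k\ge1$, and let $t$ be the greatest length of a word $\nu$ with $E(\nu)\neq0$.
\begin{itemize}
\item[(a)] As $\nu$ runs through the refinements of $\mu$ of length $t$, the maps $m:E(\nu)\to E(\mu)$ are jointly surjective and the maps $\Delta:E(\mu)\to E(\nu)$ are jointly injective.
\item[(b)] $E$ is the restriction, along $A_w\mapsto\bigoplus_uA_{(w,u)}$, of a functor $\tilde E$ on $\B_2$ which vanishes outside total bidegree $(k,t)$.
\end{itemize}
\end{pro}

\Proof Let $E'(\mu)$ be the sum of these images and $E''(\mu)$ the intersection of these kernels. Clearly $E'$ is stable under $m$ and $c^{\pm1}$. It is stable under $\Delta$ by (\ref{mackey}): if $\nu$ has length $t$, only terms with $\rho=\nu$ act non-trivially, and then $\rho'$ has length $t$. Dually, $E''$ is a subsystem. On words of length $t$ we have $E'=E$ and $E''=0$. Simplicity gives (a).

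Say that a refinement of $\mu=(\mu_1,\dots,\mu_s)$ has {\it type} $\tau=(t_1,\dots,t_s)$ if it has $t_j$ letters over $\mu_j$. For $\sum t_j=t$ let $E(\mu;\tau)$ be the sum of the images of the $E(\nu)$ of type $\tau$. If $\nu$ and $\nu'$ have length $t$ and different types $\tau,\tau'$, then every $\rho$ in (\ref{mackey}) has length at least $\sum\max(t_j,t'_j)>t$. So $E(\nu)\to E(\mu)\to E(\nu')$ is zero. Together with (a), this gives
$$E(\mu)=\bigoplus_\tau E(\mu;\tau).$$

Put $\tilde E((\mu_1,t_1),\dots,(\mu_s,t_s))=E(\mu;\tau)$. The operator $m$ adds two adjacent $t_j$, and $c$ interchanges them. By (\ref{mackey}), with $\rho=\nu$, the operator $\Delta$ is a sum of components, each of which splits one $t_j$ into two and preserves the others. The relations of $\B_2$ are the homogeneous components of the relations of $\B$, so they hold. \Q

\section{Factorisation by slopes.}

The {\it slope} of a non-zero bidegree $(w,t)$ is $w/t$. We fix $k$ and disregard all weights greater than $k$. Let $1=\theta_1<\dots<\theta_N$ be the possible slopes.

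\begin{pro}\label{slope}
Let $A$ be a bigraded bialgebra in a braided monoidal category. There are subalgebras $Q^\theta$, which are direct summands of $A$ concentrated in degree $0$ and in the degrees of slope $\theta$, with the following properties.
\begin{itemize}
\item[(a)] The components of $\Delta$ of slope $\theta$ make $Q^\theta$ a bialgebra.
\item[(b)] The multiplication $Q^{\theta_1}\otimes\dots\otimes Q^{\theta_N}\to A$ is an isomorphism.
\item[(c)] For every functor $\Phi$ to finite dimensional vector spaces, in each weight and degree,
$$\dim H^r\Phi(\Br A)\le\dim H^r\Phi(\Br Q^{\theta_N}\otimes\dots\otimes\Br Q^{\theta_1}).$$
\end{itemize}
\end{pro}

\Proof Call a direct summand an {\it absolute kernel} of a family of maps if every functor to vector spaces sends it to the joint kernel of these maps. Using the functors $\Hom(T,Y\otimes-\otimes Y')$, we can verify inclusions in absolute kernels just as for vector spaces.

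We show by induction on $j$ that each $A_\alpha$ contains an absolute kernel $K^j_\alpha$ of the components $\Delta_{\beta,\alpha-\beta}$ with $\beta$ non-zero and of slope less than $\theta_j$. We allow $\beta=\alpha$, and put $\theta_{N+1}=\infty$. Thus $K^1=A$, and $K^{N+1}$ will be $\one$.

Suppose that $K=K^j$ exists, and write $\theta=\theta_j$. Then $K$ vanishes in degrees of slope less than $\theta$. It is a subalgebra, because $\Delta$ is multiplicative and a sum of degrees of slope at least $\theta$ has slope at least $\theta$. By coassociativity, $\Delta(K)\subset K\otimes A$. Let $Q=Q^\theta$ be the part of $K$ in degree $0$ and in slope $\theta$. It is a subalgebra, and the projection $\pi:K\to Q$ is an algebra map, since the degrees of greater slope form an ideal.

If $\beta$ is zero or has slope $\theta$, and $\gamma$ has smaller slope, then $\beta+\gamma$ has slope less than $\theta$. By coassociativity, therefore, the algebra map $\delta=(\pi\otimes1)\Delta$ sends $K$ into $Q\otimes K$. It is coassociative and counital, and it sends $Q$ into $Q\otimes Q$. This proves (a), and shows that $K$ is a left Hopf module over $Q$.

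We now use the fundamental theorem of Hopf modules, which holds in any braided category in which idempotents split \cite{BD}. It gives a direct summand $J\subset K$, the coinvariants, such that multiplication $Q\otimes J\to K$ is an isomorphism identifying $\delta$ with $\Delta_Q\otimes1$. The components of $\delta$ with non-zero left degree vanish on $J$. On the complement $Q^+\otimes J$ they are jointly split injective, by the counit axiom. So $J$ is their absolute kernel, and $K^{j+1}=J$. This completes the induction and proves (b).

For (c), call a chain map an {\it equivalence} if every functor sends it to a quasi-isomorphism. In each weight all our complexes are bounded, so equivalences are preserved by tensor products and can be detected on the graded pieces of a termwise split filtration. Write $B(-,-,-)$ for the two-sided bar complex, and regard $Q$ as a left $K$-module through $\pi$.

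Under $K\cong Q\otimes J$ the map $\pi$ is $1\otimes\varepsilon$. So $\pi$ induces a $K$-linear equivalence $B(K,J,\one)\to Q$. We obtain equivalences
$$B(\one,K,Q)\longleftarrow B(\one,K,B(K,J,\one))\longrightarrow\Br J .$$
Similarly the $K$-linear equivalence $B(Q,Q,\one)\to\one$ gives an equivalence
$$B(\one,K,B(Q,Q,\one))\longrightarrow\Br K .$$
Filter its source by the total weight of the letters of the inner bar complex. The associated graded complex is $B(\one,K,Q)\otimes\Br Q$. Hence, for any bounded complex $Y$,
$$\dim H^r\Phi(\Br K\otimes Y)\le\dim H^r\Phi(\Br J\otimes\Br Q\otimes Y).$$
Applying this for $j=1,\dots,N$ proves (c). \Q

Write $\theta=a_\theta/b_\theta$ in lowest terms. We regard $Q^\theta$ as a graded bialgebra, with $Q^\theta_l$ in bidegree $(la_\theta,lb_\theta)$. Observe that
$$a_1=1,\qquad a_\theta\ge2\quad\text{for }\theta>1 .$$

Now take for $A$ the universal bialgebra in $\B_2$, and let $E$ and $\tilde E$ be as in Proposition \ref{simple}. For every family $(l_\theta)$ with $\sum a_\theta l_\theta=k$, the spaces
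\begin{equation}\label{Z}
Z_{(l_\theta)}\big((\mu^\theta)_\theta\big)=\tilde E\Big(\bigotimes_\theta Q^\theta_{\mu^\theta}\Big)
\end{equation}
form a system in each variable, of weight $l_\theta$ in the variable $\theta$. By (c), the cohomology of $E$ is bounded by that of the total complexes of the $Z_{(l_\theta)}$. If $t<k$, then $Z_{(l_\theta)}=0$ unless all $l_\theta<k$.

Introduce variables $q_{\theta,l}$ of weight $la_\theta$, with $q_{\theta,0}=1$. Pair a monomial in them with $\tilde E$ by taking the dimension of $\tilde E$ on the corresponding tensor product of the $Q^\theta_l$. By (b), $\langle\Psi,E\rangle$ can be computed by substituting
$$h_j=\sum_{\sum a_\theta l_\theta=j}\ \prod_\theta q_{\theta,l_\theta}$$
in $\Psi$ and pairing with $\tilde E$. A power of a sum of monomials dominates the sum of their powers. Therefore
\begin{equation}\label{super}
h_1=q_{1,1},\qquad \Gamma(h)\ \ge\ \prod_\theta\Gamma(q_\theta).
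\end{equation}

\section{Homology of braid groups.}

\begin{lemma}\label{golod}
Let $E$ be a system of weight $k\ge2$ in which all multiplications are surjective. For $2\le a\le k$ define a system of weight $k-a$ by
$$W_a(\mu)=\ker\big(m:E(\mu,a-1,1)\to E(\mu,a)\big).$$
Then $\dim H^r(E)\le\sum_a\dim H^{r-a+2}(W_a)$.
\end{lemma}

\Proof Every word of weight $k$ has the form $(\mu,a)$ or $(\mu,a-1,1)$ for exactly one $a\ge2$. The differential does not decrease $a$, so $a$ defines a filtration. Up to a shift, the $a$-th graded piece is the cone of the surjective map between the bar complexes of $E(-,a-1,1)$ and $E(-,a)$. Its cohomology is that of $W_a$, shifted by $a-2$. \Q

\begin{theorem}\label{main}
Let $0\le i<2^D$, and put $\Psi_{D,i}=(1-h_1)^{-1}[\Gamma^D]_{\le2i}$. Then every system $E$ satisfies
$$\beta_i(E)\le\langle\Psi_{D,i},E\rangle .$$
\end{theorem}

\Proof If $i=0$ or the weight $k$ is at most $1$, then $\beta_i(E)\le\dim E(1,\dots,1)$ and the claim is clear. This covers $D=0$. We use induction on $D$ and, for fixed $D$, on $k$. The left side is subadditive and the right side is additive, so we may assume that $E$ is simple. Let $t$ be as in Proposition \ref{simple}.

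\medskip\noindent{\it Case $t=k$.} All multiplications are surjective, so Lemma \ref{golod} applies. Moreover $\dim W_a(\mu)=\dim E(\mu,a-1,1)-\dim E(\mu,a)$. By induction on $k$,
$$\beta_i(E)\le\sum_a\beta_i(W_a)\le\langle\,\omega\,\Psi_{D,i},E\rangle,\qquad \omega=\sum_{a\ge2}(h_{a-1}h_1-h_a).$$
But $\omega=1-(1-h_1)\sum_{j\ge0}h_j$. Hence
$$\omega\,\Psi_{D,i}=\Psi_{D,i}-\Big(\sum_{j\ge0}h_j\Big)[\Gamma^D]_{\le2i}\ \le\ \Psi_{D,i}.$$

\medskip\noindent{\it Case $t<k$.} We estimate the contribution of each family (\ref{Z}) by Lemma \ref{multi}. Put $u=\sum_{\theta>1}a_\theta l_\theta$, so that $l_1=k-u$. We may assume that $u>0$. Iterated cohomology in degrees $(r_\theta)$ contributes to the degree
$$r=\sum_\theta\big((a_\theta-1)l_\theta+r_\theta\big).$$
Suppose that $r\le i$. Since $a_\theta\ge2$ for $\theta>1$, we have $u\le2i$ and $r_1\le i-u/2$. In the variable $\theta=1$ the weight is less than $k$, so by induction on $k$ we may use the series
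$$(1-q_{1,1})^{-1}[\Gamma(q_1)^D]_{\le2i-u}.$$
If $\theta>1$ and $l_\theta>0$, then $r_\theta<l_\theta$, and so $2r_\theta<l_\theta+r_\theta\le i<2^D$. Thus $r_\theta<2^{D-1}$. By induction on $D$, and by (\ref{pad}), in this variable we may use the series
$$(1-q_{\theta,1})^{-1}\,\Gamma(q_\theta)^{D-1}\ \le\ \Gamma(q_\theta)^D .$$
The series $\Gamma(q_\theta)^D$ also serves when $l_\theta=0$. Summing over all families gives
$$\beta_i(E)\le\Big\langle(1-q_{1,1})^{-1}\Big[\prod_\theta\Gamma(q_\theta)^D\Big]_{\le2i},\ \tilde E\Big\rangle .$$
By (\ref{super}) this is at most $\langle\Psi_{D,i},E\rangle$. \Q

\noindent{\bf Proof of Theorem \ref{A}.} Homology with coefficients in $V$ is dual to cohomology with coefficients in $V^*$. By (\ref{FN}) it is enough to apply Theorem \ref{main} to a shuffle system, where every $E(\mu)$ has dimension $\dim V$. The bound is $\dim V$ times the number of families of non-negative integers $(j_{s,d})$, with $1\le d\le D$ and $\sum2^sj_{s,d}\le2i$. Only $s\le D$ can occur, so there are at most $(2i+1)^{D(D+1)}$ families. The last statement follows because the homology vanishes above degree $k-1$. \Q

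For bialgebras of vector spaces a single copy of $\Gamma$ suffices. By a {\it braided bialgebra} we mean a monoidal functor from $\B$ to finite dimensional vector spaces.

\begin{theorem}\label{bialgebra}
Let $A$ be a braided bialgebra and $d_j=\dim A_j$. Then the weight $k$ part of $\operatorname{Tor}^A_*(\F,\F)$ has dimension at most
$$\sum_{j_0+2j_1+4j_2+\dots=k}d_{j_0}\,d_{j_1}^{\,2}\,d_{j_2}^{\,4}\cdots .$$
\end{theorem}

\Proof The sum is the weight $k$ part of $\Gamma(d)$. We use induction on $k$. The powers of the augmentation ideal are compatible with $m$, $\Delta$ and $c$. So the associated graded object is a monoidal functor on $\B_2$. It has the same $d_j$, and its Tor is at least as large. By Proposition \ref{slope}(c) and (\ref{super}), it is enough to prove the bound for each $Q^\theta$ in the weights $l$ with $la_\theta\le k$. For $\theta>1$ this is the induction hypothesis.

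The algebra $Q^1$ is the part of slope $1$, so it is generated in weight one. Let $e_l=\dim Q^1_l$, and let $P_l$ be the dimension of its Tor in weight $l$. Then $P_0=1$ and $P_1=e_1$. In Lemma \ref{golod} the system $W_a$ is now a sum of $e_{a-1}e_1-e_a$ copies of the system given by $Q^1$. By induction on $l\ge2$,
$$P_l\le\sum_{a=2}^l(e_{a-1}e_1-e_a)\,e_1^{\,l-a}=e_1^{\,l}-e_l\le e_1^{\,l}.$$
This is enough, by (\ref{pad}). \Q

\noindent{\bf Proof of Theorem \ref{B}.} Apply Theorem \ref{bialgebra} to the quantum shuffle algebra of $X^*$, with its braiding twisted by a sign. Then $d_j=(\dim X)^j$, and the bound is $b(k)(\dim X)^k$. Now use (\ref{FN}). The case of equality is Fuks' computation. \Q

\begin{cor}
Let $G$ be a finite group and $C\subset G$ a union of conjugacy classes. Over any field, the Hurwitz space of marked $G$-covers of the disc with $k$ branch points and local monodromy in $C$ has total Betti number at most $b(k)\,|C|^k$.
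\end{cor}

\Proof Its homology is $H_*(B_k;X^{\otimes k})$, where $X$ has basis $C$ and the braiding is given by conjugation \cite{ETW}. \Q

Thus the exponential growth rate of these Betti numbers is at most $|C|$, where (\ref{classical}) gives $2|C|$.

\section{Configuration spaces in higher dimensions.}

\begin{theorem}\label{higher}
Fix $n\ge2$. For every field and every finite dimensional representation $V$ of $\Sigma_k$, the Borel--Moore homology of $U_k(\R^n)$ with coefficients in $V$ has dimension at most $e^{o(k)}\dim V$. The function $o(k)$ depends only on $n$.
\end{theorem}

Put $g=n-1$. Call a system {\it commutative} if $c^2=1$ and $mc=m$. The shuffle system of a representation of $\Sigma_k$ is commutative, and so are subquotients of commutative systems.

For a commutative graded algebra $A$ in a symmetric monoidal category and a pointed simplicial set $Y$, let $L(Y;A)$ be the Loday construction. This is the simplicial object with one tensor factor $A$ for each non-basepoint simplex of $Y$. For a commutative system $E$, let $\lambda(E)$ be the total dimension of the homology of $E(L(S^g;A))$. It is subadditive in exact sequences.

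We claim that $\lambda(E_{V\otimes\mathrm{sgn}})$ is the dimension in Theorem \ref{higher}. Indeed, consider the square-zero algebra $\one\oplus X$, with $X$ of weight one and $X^{\otimes k}$ evaluated as $V$. The weight $k$ part of $L(S^n;\one\oplus X)$ is the chain complex of $(S^n)^{\wedge k}$ modulo the fat diagonal, tensored over $\Sigma_k$ with $V$. So it computes this Borel--Moore homology. On the other hand, $L(S^g\wedge S^1;\one\oplus X)$ is the diagonal of $L(S^g;L(S^1;\one\oplus X))$. The normalised complex of $L(S^1;\one\oplus X)$ has $X^{\otimes j}$ in degree $j$, zero differential, and the signed shuffle product. The Eilenberg--Zilber theorem proves the claim.

\begin{lemma}\label{bredon}
Let $\alpha(k)$ be the supremum of $\lambda(E)/\dim E(1,\dots,1)$ over all fields and all simple commutative systems of weight $k$ with $t=k$. Then $\alpha(k)\le(g+1)^k$ and $\alpha(k)\le e^{o(k)}$.
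\end{lemma}

\Proof Put $V=E(1,\dots,1)$, and write $N_H=\sum_{x\in H}x$ for a subgroup $H$ of $\Sigma_k$. By Proposition \ref{simple}(a) and (\ref{mackey}), $E(\mu)$ is the image $N_{\Sigma_\mu}V$ of the norm of the Young subgroup, and the multiplications are the transfers. Hence $E(L(S^g;A))=N_{\Sigma_k}(C\otimes V)$, where $C$ is the reduced simplicial chain complex of $S^{gk}=(S^g)^{\wedge k}$.

For any subgroup $H$, the complex $N_H(C\otimes V)$ computes the Bredon homology of the $H$-space $S^{gk}$ with coefficients $H/H'\mapsto N_{H'}V$. Each orbit of cells in an $H$-CW structure contributes at most $\dim V$ to it. If the index of $H$ is invertible in $\F$, then inclusion and transfer make $N_{\Sigma_k}(C\otimes V)$ a retract of $N_H(C\otimes V)$. So we have to count orbits of cells for a suitable $H$.

Sorting $r$ points of $\R^d$ lexicographically, with coincidences allowed, gives a $\Sigma_r$-CW structure on $S^{dr}$ with at most $(d+1)^r$ orbits of cells besides the base point. This proves the first bound.

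If the characteristic $p$ is zero or exceeds $k$, take $H$ trivial; then $\lambda(E)\le\dim V$. Otherwise let $q>1$ be a power of $p$, and write $k=qr+k'$ with $0\le k'<q$. Take
$$H=(P\wr\Sigma_r)\times P',$$
where $P$ and $P'$ are Sylow $p$-subgroups of $\Sigma_q$ and $\Sigma_{k'}$. Its index is prime to $p$. Choose equivariant cell structures on $S^{gq}$ and $S^{gk'}$, with $M$ and $M'$ orbits of cells besides the base point. Let $d_1,\dots,d_M\le gq$ be the dimensions of the cells of $S^{gq}$.

Filter $(S^{gq})^{\wedge r}$ by the sum of the dimensions of the cells containing the $r$ coordinates. The quotients are wedges of spaces indexed by the decompositions $r=r_1+\dots+r_M$. Each of these spaces is induced from $\bigwedge_jS^{d_jr_j}$, on which the stabiliser acts through $\prod_j\Sigma_{r_j}$. Therefore
$$\lambda(E)\le\binom{r+M-1}{r}(gq+1)^r\,M'\dim V .$$

Fix $q_0\ge2$. If $p\le q_0$, let $q$ be the least power of $p$ with $q\ge q_0$. Then $M$ and $M'$ are bounded in terms of $q_0$ and $g$, and the binomial coefficient is bounded by a polynomial in $k$. If $p>q_0$, let $q=p$. Then $M'=1$, the standard cells of a lens space give $M\le gp$, and the binomial coefficient is at most $M^r$. In all cases
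$$\limsup_k\frac{\log\alpha(k)}{k}\le\sup_{q\ge q_0}\frac{2\log(gq+1)}{q}.$$
The right side tends to zero as $q_0$ grows. \Q

\noindent{\bf Proof of Theorem \ref{higher}.} Suppose that $\alpha(l)\le\binom{l+e-1}{l}$ for all $1\le l\le k$, where $e$ is a positive integer. We show by induction on $l\le k$ that
$$\lambda(E)\le\langle\Gamma^e,E\rangle$$
for every commutative system $E$ of weight $l$. Weight zero is clear, and we may assume that $E$ is simple.

If $t=l$, the claim follows from $\Gamma^e\ge(1-h_1)^{-e}$. If $t<l$, apply Proposition \ref{slope} to the universal commutative bigraded bialgebra in a symmetric category, on which $\tilde E$ is defined. The isomorphism in part (b) is now an isomorphism of algebras. By the Eilenberg--Zilber theorem, $L(S^g;A)$ is equivalent to the tensor product of the $L(S^g;Q^\theta)$. All the weights $l_\theta$ are less than $l$. The claim follows from the induction hypothesis, the argument of Lemma \ref{multi}, and (\ref{super}).

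Given $\delta>0$, take $e=\lceil\delta k\rceil+1$. Then $\binom{l+e-1}{l}\ge(1+\delta k/l)^l\ge(1+\delta)^l$ for $1\le l\le k$. By Lemma \ref{bredon} this is at least $\alpha(l)$ when $l$ exceeds a constant depending on $\delta$. For the remaining $l$ it is at least $(g+1)^l$ once $k$ is large. So our supposition holds for large $k$.

Put $f(x)=\sum_jb(j)x^j$. For a shuffle system we obtain
$$\lambda(E_V)\le x^{-k}f(x)^{\delta k+2}\dim V\qquad(0<x<1).$$
The exponential growth rate of this bound is $-\log x+\delta\log f(x)$. Let $\delta\to0$ and then $x\to1$. \Q

\section{Coherence laws for $n$-fold loop spaces.}

It remains to turn the bounds on homology into cells. We use two facts about the group ring $\Z G$ of a finite group. If every localisation $M_{(p)}$ of a finitely generated module $M$ is generated by $r$ elements, then $M$ is generated by $r+1$ elements \cite{Sw}. A finitely generated stably free module of rank at least two is free \cite{Bass}.

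\begin{lemma}\label{wall}
Let $C$ be a complex of finitely generated free $\Z G$-modules in degrees $0,\dots,d$. Let $\kappa$ be an integer such that $\dim H^*(C;S)\le\kappa\dim S$ for every prime $p$ and every simple $\F_pG$-module $S$. Then $C$ is homotopy equivalent to a free complex of total rank at most $(d+3)^2(\kappa+1)$.

Suppose further that $C$ is the relative chain complex of an equivariant map $Y\to Y'$ of simply connected free $G$-complexes, and that $H_j(C)=0$ for $j<3$. Then the map becomes an equivalence after attaching at most that many free orbits of cells to $Y$.
\end{lemma}

\Proof We build a free complex $T\to C$ one degree at a time, with $T_j$ of rank $r_j$. Suppose that the cone $C'$ of $T_{<j}\to C$ has no homology below degree $j$, and put $M=H_j(C')$. Then
$$\dim\Hom_G(M,S)=\dim H^j(C';S)\le(\kappa+r_{j-1})\dim S$$
by the long exact sequence. By Nakayama's lemma each $M_{(p)}$ is generated by $\kappa+r_{j-1}$ elements. So we can kill $M$ with $r_j\le r_{j-1}+\kappa+1$ generators, and $r_j\le(j+1)(\kappa+1)$.

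After the step $j=d$, the homology of the cone is a stably free direct summand of $T_d$, placed in degree $d+1$. Adding two trivially attached generators to $T_d$ makes it free. We kill it with at most $r_d+2$ generators. Adding up the ranks gives the bound.

In the topological situation, the relative Hurewicz theorem realises each step by attaching cells. \Q

\noindent{\bf Proof of Theorem \ref{C}.} Let $F_n$ be the Fulton--MacPherson operad. We recall its properties from \cite{GJ,Sal}. It is an $E_n$-operad. For $k\ge2$, the space $F_n(k)$ is a compact manifold with corners with a free action of $\Sigma_k$. Its interior is the ordered configuration space modulo translations and dilations. Its closed strata are indexed by trees and are products of spaces $F_n(j)$. The suboperad $F_n^{(k)}$ generated by the arities at most $k$ is obtained from $F_n^{(k-1)}$ by freely attaching $F_n(k)$ along $\partial F_n(k)=F_n^{(k-1)}(k)$.

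So the homology of the pair $(F_n(k),\partial F_n(k))$, with coefficients in a representation of $\Sigma_k$, is the Borel--Moore homology of $U_k(\R^n)$ shifted by $n+1$. By the Fox--Neuwirth decomposition it vanishes below degree $k-2$. The pair has dimension less than $nk$.

(a) Let $n\ge3$ and $k\ge5$. All closed strata of $F_n(k)$ are simply connected. The nerve of the covering of the boundary by faces is the complex of trees, which is a wedge of $(k-3)$-spheres \cite{RW}. Hence the boundary is simply connected too. Lemma \ref{wall} therefore applies to the pair, with $\kappa=e^{o(k)}$ by Theorem \ref{higher}.

Suppose that we have a cell operad $P^{(k-1)}$, generated in arities less than $k$, and a weak equivalence $P^{(k-1)}\to F_n^{(k-1)}$. Then $P^{(k-1)}(k)\to\partial F_n(k)$ is an equivalence. So we can attach $e^{o(k)}$ free orbits of cells to $P^{(k-1)}(k)$ to obtain a space equivalent to $F_n(k)$. For $k\le4$ any finite number of orbits will do. Attach the same cells to the operad $P^{(k-1)}$ as generators, and call the result $P^{(k)}$.

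The map $P^{(k)}\to F_n^{(k)}$ is induced by a levelwise weak equivalence of pushout diagrams of cofibrant operads along cofibrations \cite{BM}. So it is a weak equivalence. The union of the $P^{(k)}$ is the required operad.

(b) The same induction works in chain complexes. Singular chains preserve the homotopy pushouts above, by the filtration by trees and the Eilenberg--Zilber theorem. We need only the algebraic half of Lemma \ref{wall}. By Poincar\'e duality, the Borel--Moore homology of $U_k(\R^2)$ is the cohomology of $B_k$. So Theorem \ref{A} gives $\kappa=\exp(O(\log^3k))$.

(c) Taking the indecomposables of an operad is a left Quillen functor. Hence the coherence laws of arity $k$ of any cell model are a basis of a complex which computes $H_*(F_n(k)/\Sigma_k,\partial F_n(k)/\Sigma_k;\F_2)$. By duality their number is at least $\dim H_*(U_k(\R^n);\F_2)$.

By \cite{Co}, the direct sum of these homology groups over $k$ is a polynomial algebra with $\binom{s+n-2}{n-2}$ generators of weight $2^s$ for each $s\ge0$. The number of generators of weight between $2$ and $\sqrt k$ has order $\log^{n-1}k$. For large $k$, their exponents can be chosen independently between $0$ and $k^{1/3}$, and the monomial can be completed to weight $k$ with the generator of weight one. This gives at least $\exp(c_n\log^nk)$ monomials. \Q

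\Remark The number of coherence laws thus grows faster than any polynomial and more slowly than any exponential, for spaces when $n\ge3$ and for chains when $n\ge2$. Several questions remain open. We have not proved (a) for $n=2$: the fundamental group is then the braid group, and Lemma \ref{wall} does not apply to it. We do not know whether $b(k)$ is the optimal constant for all representations of $B_k$, or whether the lower bound in (c) has the right order. Finally, the small models are obtained by an existence argument, and it would be interesting to describe their cells combinatorially.

\begin{thebibliography}{99}
\bibitem{An} D.~Anick, On the homology of associative algebras, Trans. Amer. Math. Soc. 296 (1986).
\bibitem{Bass} H.~Bass, Algebraic $K$-theory, Benjamin, 1968.
\bibitem{B1} M.~A.~Batanin, The combinatorics of iterated loop spaces, arXiv:math/0301221.
\bibitem{B2} M.~A.~Batanin, Symmetrisation of $n$-operads and compactification of real configuration spaces, Adv. Math. 211 (2007).
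\bibitem{BM} C.~Berger, I.~Moerdijk, Axiomatic homotopy theory for operads, Comment. Math. Helv. 78 (2003).
\bibitem{BD} Yu.~Bespalov, B.~Drabant, Hopf (bi-)modules and crossed modules in braided monoidal categories, J. Pure Appl. Algebra 123 (1998).
\bibitem{Co} F.~R.~Cohen, The homology of $\mathcal C_{n+1}$-spaces, in Lecture Notes in Math. 533, Springer, 1976.
\bibitem{DS} C.~De Concini, M.~Salvetti, Cohomology of Artin groups, Math. Res. Lett. 3 (1996).
\bibitem{ES} J.~Ellenberg, M.~Shusterman, Averages of arithmetic functions over conductors of function fields, arXiv:2601.01242.
\bibitem{ETW} J.~Ellenberg, T.~Tran, C.~Westerland, Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields, arXiv:1701.04541.
\bibitem{EVW} J.~Ellenberg, A.~Venkatesh, C.~Westerland, Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields, Ann. of Math. 183 (2016).
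\bibitem{FN} R.~Fox, L.~Neuwirth, The braid groups, Math. Scand. 10 (1962).
\bibitem{Fuks} D.~B.~Fuks, Cohomologies of the braid group mod 2, Funct. Anal. Appl. 4 (1970).
\bibitem{GJ} E.~Getzler, J.~D.~S.~Jones, Operads, homotopy algebra and iterated integrals for double loop spaces, arXiv:hep-th/9403055.
\bibitem{GH} M.~Gra\~na, I.~Heckenberger, On a factorization of graded Hopf algebras using Lyndon words, arXiv:math/0608678.
\bibitem{KS} M.~Kapranov, V.~Schechtman, PROBs and perverse sheaves I. Symmetric products, arXiv:2102.13321.
\bibitem{LL} A.~Landesman, I.~Levy, Homological stability for Hurwitz spaces and applications, preprint, 2025.
\bibitem{Ma} Z.~Y.~Ma, Optimal homological stability: bounding secondary terms of Cohen--Lenstra moments and $S_d$-fields over $\F_q[t]$, arXiv:2611.23721.
\bibitem{Mah} K.~Mahler, On a special functional equation, J. London Math. Soc. 15 (1940).
\bibitem{Mar} M.~Markl, An $E_\infty$-extension of the associahedra and the Tamarkin cell mystery, arXiv:math/0304161.
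\bibitem{Re} M.~Reineke, The Harder--Narasimhan system in quantum groups and cohomology of quiver moduli, Invent. Math. 152 (2003).
\bibitem{RW} A.~Robinson, S.~Whitehouse, The tree representation of $\Sigma_{n+1}$, J. Pure Appl. Algebra 111 (1996).
\bibitem{Ro} M.~Rosso, Quantum groups and quantum shuffles, Invent. Math. 133 (1998).
\bibitem{Sal} P.~Salvatore, Configuration spaces with summable labels, arXiv:math/9907073.
\bibitem{St} J.~Stasheff, Homotopy associativity of $H$-spaces I, II, Trans. Amer. Math. Soc. 108 (1963).
\bibitem{Sw} R.~G.~Swan, The number of generators of a module, Math. Z. 102 (1967).
\bibitem{Wa} C.~T.~C.~Wall, Finiteness conditions for CW-complexes, Ann. of Math. 81 (1965).
\bibitem{We} C.~Westerland, Structure theorems for braided Hopf algebras, preprint, 2024.
\end{thebibliography}

\end{document}
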